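\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Leb}{{\mathcal L}}
\newcommand{\Ex}{{\mathcal E}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}

\begin{document}

\title[Monotone cuts and measured descent]{Monotone cuts and the
optimality of measured descent in~$L^1$}
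\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Measured descent embeds every $n$-point metric space with doubling
constant $\la$ in $L^1$ with distortion $O(\sqrt{\log\la\,\log n})$. We
prove that this is optimal for all $\la\leq n$ above an absolute
constant. Optimality was known at the two ends of the range, and for
$L^p$ targets with $p>1$. The same construction shows that the bound
$O(\sqrt{\log k\,\log n})$ on the flow-cut gap of graphs of treewidth
$k$ is sharp once $k\geq(\log n)^{1+\delta}$, and that the worst $L^1$
distortion of graphs of pathwidth $k$ is polynomial in $k$. Following
Cheeger and Kleiner, we use differentiation to reduce these questions to
the rigidity of monotone cuts, for which we prove a sharp estimate in
the plane.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}
\label{sec-intro}

This paper concerns bi-Lipschitz embeddings of finite metric spaces in
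$L^1$, a subject tied to multicommodity flows and the sparsest cut
problem by \cite{llr,ar,gnrs}. Many of the best general embeddings come
from the measured descent method of Krauthgamer, Lee, Mendel and Naor
\cite{klmn}. That method produces maps into Hilbert space, so one might
hope to improve on it when the target is the larger space $L^1$. Our
purpose is to show that for doubling spaces no improvement is possible,
whatever the doubling constant. We then draw similar conclusions for
graphs of small width.

Throughout, $c_1(X)$ is the infimum of the numbers $D$ for which there is
a map $f:X\to L^1$ with $d(x,y)\leq\|f(x)-f(y)\|\leq D\,d(x,y)$ for all
$x,y\in X$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide absolute
constants, and logarithms are to base $2$.

\subsection*{An approach through monotone cuts}
Our starting point is the proof by Cheeger and Kleiner \cite{ckmon} that
the Heisenberg group has no bi-Lipschitz embedding in $L^1$. It has three
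stages. Metric differentiation replaces a given Lipschitz map by one
which sends lines to geodesics. The distance induced by the new map is a
superposition of cut metrics, and the geodesic property forces almost
every cut to be {\bf monotone}, meaning that almost every line crosses it
at most once. Finally, monotone cuts are so rigid that they cannot
separate certain pairs of points.

We apply this scheme to a finite graph which is a union of many square
grids, called sheets. Two sheets may be glued along a square frame while
staying apart over the hole that the frame surrounds. A monotone cut
meets each sheet in a half-plane, so what it does over the hole is
dictated by what it does on the frame. It is therefore unable to
distinguish the two sheets there. To get sharp bounds, we turn each stage
of this reasoning into an inequality which loses only a constant factor.

\subsection*{Doubling metric spaces}
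The {\bf doubling constant} of a metric space is the least $\la$ such
that each closed ball can be covered by $\la$ closed balls of half the
radius. If $X$ has $n$ points and doubling constant $\la$, then by
\cite{gkl,klmn},
\begin{equation}
\label{eqn-descent}
c_1(X)\;\lesssim\;\sqrt{\log\la\,\log n}\,.
\end{equation}
Expanders show that (\ref{eqn-descent}) is sharp when
$\log\la\asymp\log n$ \cite{llr,ar}. Naor and Young \cite{ny18} proved
that it is sharp for bounded $\la$. Jaffe, Lee and Moharrami \cite{jlm}
proved that the corresponding estimate for $L^p$ is sharp in the whole
range of $\la$, for each fixed $p>1$. For $L^1$ the intermediate range
was left open in \cite{jlm} and \cite[Section 1.7.2]{ny17}. The examples
just mentioned give the lower bound $\max\{\log\la,\sqrt{\log n}\}$,
which can fall short of (\ref{eqn-descent}) by a factor $(\log n)^{1/4}$.

\begin{theorem}
\label{thm-main}
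There is an absolute constant $\la_0$ such that whenever
$\la_0\leq\la\leq n$, there is a metric space $X$ with at most $n$ points
and doubling constant at most $\la$ for which
$$
c_1(X)\;\gtrsim\;\sqrt{\log\la\,\log n}\,.
$$
Consequently, the largest $L^1$ distortion of such a space is
$\asymp\sqrt{\log\la\,\log n}$.
\end{theorem}

\subsection*{Graphs of small width}
We give connected graphs their shortest path metrics. The largest
flow-cut gap of a multicommodity flow problem on a graph $G$ equals the
supremum of $c_1(G)$ over all choices of edge lengths \cite{gnrs}.
Combined with the padded decompositions of \cite{ffi,cf}, measured
descent bounds this gap by $O(\sqrt{\log k\,\log n})$ for $n$-vertex
graphs which have treewidth at most $k$ or exclude a $K_k$ minor. For
fixed treewidth the gap is in fact bounded independently of $n$,
according to the recent preprint \cite{openai}. We show that the picture
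changes as soon as the treewidth is of order $\log n$.

\begin{theorem}
\label{thm-treewidth}
Whenever $n\geq2$ and $\la_0\log n\leq k\leq n$, there is an unweighted
graph $G$ with at most $n$ vertices and treewidth at most $k$ such that
$$
c_1(G)\;\gtrsim\;\sqrt{\log\Big(\frac{k}{\log n}\Big)\,\log n}\,.
$$
Consequently, for fixed $\delta>0$ and $(\log n)^{1+\delta}\leq k\leq n$,
the largest flow-cut gap of an $n$-vertex graph of treewidth at most $k$
has order $\sqrt{\log k\,\log n}$ as $n\to\infty$, with constants
depending on $\delta$. The same holds for $K_k$-minor-free graphs.
\end{theorem}

Abraham, Filtser, Gupta and Neiman \cite{afgn} proved that
$c_1(G)\lesssim\sqrt k$ if $G$ has a shortest path decomposition of depth
$k$, and hence also if $G$ has pathwidth $k$. Their bounds for $L^p$ are
sharp when $p>1$. A lower bound for $p=1$ appeared in an early version of
that paper and was later withdrawn, and the only one we have found in the
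literature is the bound $\log k$ given by expanders.

\begin{theorem}
\label{thm-pathwidth}
Let $k\geq1$.
\begin{enumerate}
\item There is an unweighted graph $X$ with a shortest path decomposition
of depth at most $k$ such that $c_1(X)\gtrsim\sqrt k$. This is sharp.
\item There is an unweighted graph $G$ of pathwidth at most $k$ such that
$c_1(G)\gtrsim k^{1/4}$.
\end{enumerate}
\end{theorem}

\subsection*{Discussion of the proof}
The examples depend on two integers $m$ and $N$. There are $N$ scales,
and a sheet is specified by choosing, for each scale, a vertex of an
$m$-vertex expander. Two sheets whose labels differ at one scale, along
one edge of the expander, are glued over an array of frames of that
scale. Edges which share a vertex use concentric frames of different
sizes. Thus each step in the expander requires a trip from one frame to
another, and over the common center of the frames a typical pair of
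sheets is $\log m$ units apart, the unit being the scale in question.

Suppose $f$ is a $1$-Lipschitz map from this graph to $L^1$. On each
sheet we measure how far $f$ is from being geodesic along lines by the
excess in the triangle inequality for collinear triples. A telescoping
sum shows that the total excess over all scales is bounded (Proposition
\ref{prop-differentiation}). At a typical scale the excess is therefore
$O(1/N)$.

The main point is Theorem \ref{thm-rigidity}: two maps which agree on a
frame and have excess $\epsilon$ differ on the hole by $O(\sqrt\epsilon)$
on average. After passing to cuts, this becomes a statement about an
arbitrary two-coloring of the frame, namely that the points about which
the coloring is antisymmetric up to an error $t$ have area $O(t)$. We
prove it by a packing argument, and never need to approximate the cut by
a half-plane.

It follows that $f$ places neighboring sheets within $O(N^{-1/2})$ units
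of one another. By expansion the same is true of typical pairs of sheets,
so the distortion is $\gtrsim\sqrt N\log m$. On the other hand, the graph
has $m^{O(N)}$ vertices and doubling constant $m^{O(1)}$, and Theorem
\ref{thm-main} follows. For the results on width, we delete most of the
edges which cross the boundaries of the squares of each scale. This
creates small separators, while changing the distance between the ends of
an average edge by only a bounded factor.

\subsection*{Comparison with earlier work}
Differentiation of maps to $L^1$ originates in \cite{ckbv,ckmon}. Lee and
Raghavendra \cite{lr} combined it with monotonicity in the setting of
finite graphs, and Cheeger, Kleiner and Naor \cite{ckn} made the argument
of \cite{ckmon} quantitative. Proposition \ref{prop-differentiation} is a
planar version of their summation of non-monotonicity over scales.

The closest precedent for our examples is the work of Lee and
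Sidiropoulos \cite{ls}. They introduced two-dimensional analogs of the
diamond and Laakso graphs (cf.\ \cite{laakso}), studied nearly monotone
cuts in the plane, and obtained the lower bound
$\sqrt{\log n/\log\log n}$ for bounded doubling constant. The idea of
placing an expander at every scale of a recursive construction is taken
from \cite{jlm}, where the analysis rests on uniform convexity. Crossing
boundaries at a few evenly spaced places is the portal method of Arora
\cite{arora} and Talwar \cite{talwar}.

The new ingredients are the estimate of Theorem \ref{thm-rigidity}, which
has no logarithmic loss, and the use of concentric frames to couple it to
an expander. The packing argument behind the estimate is akin to the
sumset inequalities of Kneser and Brunn--Minkowski. We use no result
about the Heisenberg group, so for bounded $\la$ we also get a short
proof of the doubling lower bound of \cite{ny18}. We do not recover their
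theorem on metrics of negative type.

\subsection*{Further questions}
Theorem \ref{thm-pathwidth} shows that the distortion for pathwidth $k$
lies between $k^{1/4}$ and $k^{1/2}$, up to constants, but it does not
determine the exponent. Theorem \ref{thm-treewidth} does not give
matching bounds for all $k$ below $(\log n)^{1+o(1)}$.

\subsection*{Organization of the paper}
Notation and standard facts are gathered in Section \ref{sec-prelim}.
Sections \ref{sec-excess} and \ref{sec-rigidity} deal with maps defined
on a square, and contain the differentiation and rigidity estimates. The
examples are built in Section \ref{sec-spaces}, and Theorem
\ref{thm-main} is proved in Section \ref{sec-proofmain}. Section
\ref{sec-width} contains the proofs of Theorems \ref{thm-treewidth} and
\ref{thm-pathwidth}.

\section{Preliminaries}
\label{sec-prelim}

We write $\|\cdot\|$ for the $L^1$ norm, $\Leb$ for Lebesgue measure on
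$\R^2$, and $\E$ for the average over a finite set. Distances in the
plane are measured in the norm $|x|=\max\{|x_1|,|x_2|\}$.

\subsection{Cut metrics}
If $Y$ is a finite subset of $L^1$, there are weights $\sigma_E\geq0$,
indexed by the subsets $E\subset Y$, such that
\begin{equation}
\label{eqn-cuts}
\|y-y'\|=\sum_{E\subset Y}\sigma_E\,|\chi_E(y)-\chi_E(y')|
\qquad(y,y'\in Y)\,;
\end{equation}
see \cite[Chapter 4]{dl}. An inequality which is linear in the distances
therefore holds for finite-valued maps to $L^1$ as soon as it holds for
maps to $\{0,1\}$.

\subsection{Expanders}
There is an $h>0$ such that for every even $m\geq4$ there is a
$3$-regular graph on $m$ vertices in which each set $S$ of at most $m/2$
vertices is joined to its complement by at least $h\,\#S$ edges
\cite{bollobas}. Fix such a graph $H=H_m$, with vertex set $\Om$. Color
its edges greedily with the colors $1,\dots,5$ so that adjacent edges
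receive different colors. Let $\tau_c$ be the involution of $\Om$ which
swaps the ends of each edge of color $c$ and fixes the other vertices.
Put $b=\lceil\log m\rceil$.

\begin{lemma}
\label{lem-expander}
\mbox{}
\begin{enumerate}
\item Every $g:\Om\to L^1$ satisfies
$$
\E_{u,u'}\|g(u)-g(u')\|\;\leq\;\frac1h\sum_{c=1}^5
\E_u\|g(u)-g(\tau_cu)\|\,.
$$
\item $\E_{u,u'}\min\{d_H(u,u'),b\}\gtrsim\log m$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we may assume by (\ref{eqn-cuts}) that $g=\chi_S$ with
$\#S\leq m/2$. The left side is then at most $2\,\#S/m$, and the sum on
the right is at least $2h\,\#S/m$.

For (2), a ball of radius $s\geq0$ has fewer than $3\cdot2^s$ vertices,
so at least half of the pairs are at distance greater than $\log(m/6)$.
Also, at least $3/4$ of the pairs are at distance at least $1$. The
average is thus at least $\max\{\frac34,\frac12\log(m/6)\}$.
\end{proof}

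\subsection{Widths}
A {\bf tree decomposition} of a graph assigns a set of vertices, called a
{\bf bag}, to each node of a tree. Every edge must have both ends in some
bag, and the nodes whose bags contain a given vertex must form a nonempty
subtree. The {\bf treewidth} is the least $k$ for which this can be done
with bags of size at most $k+1$. Requiring the tree to be a path gives
the {\bf pathwidth}. Graphs of treewidth at most $k-2$ have no $K_k$
minor.

Following \cite{afgn}, a connected graph has a {\bf shortest path
decomposition of depth at most $k$}, where $k\geq1$, if it contains a
shortest path such that each component left after deleting the vertices
of that path has such a decomposition of depth at most $k-1$. When $k=1$,
this means that nothing is left.

\section{Monotonicity and quantitative differentiation}
\label{sec-excess}

Here we prove that a map from a square to $L^1$ is nearly geodesic along
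lines at most scales.

Let $\ell$ be a positive integer and $T=[0,\ell)^2$. Regard
$\La=T\cap\Z^2$ as a grid graph. A {\bf step map} is a map $f:T\to L^1$
which is constant on each square $z+[0,1)^2$, $z\in\La$. Its
{\bf variation} is
$$
\Var(f)=\sum_{zz'}\|f(z)-f(z')\|\,,
$$
the sum being over the edges of $\La$.

For any map $f$ defined at the three points $x-v$, $x$ and $x+v$, the
{\bf excess} at $(x,v)$ is the nonnegative number
\begin{align*}
\exc_f(x,v)=\|f(x+v)-f(x)\|&+\|f(x)-f(x-v)\|\\
&-\|f(x+v)-f(x-v)\|\,.
\end{align*}
It vanishes when $f$ is geodesic along the line through these points. For
a $\{0,1\}$-valued function $\chi$ it detects the failure of
monotonicity:
\begin{equation}
\label{eqn-cutexcess}
\exc_\chi(x,v)=
\begin{cases}
2&\text{if }\chi(x-v)=\chi(x+v)\neq\chi(x),\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{definition}
For a step map $f$, a vector $v\in\R^2$ and $r>0$, let
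\begin{align*}
\phi_f(v)&=\int_{\{x\,:\;x,\,x+v\in T\}}\|f(x+v)-f(x)\|\,dx\,,\\
\Exc_f(v)&=\int_{\{x\,:\;x\pm v\in T\}}\exc_f(x,v)\,dx\,,\\
\Ex_r(f)&=\int_{2r\leq|v|\leq12r}\Exc_f(v)\,\frac{dv}{|v|^3}\,.
\end{align*}
We call $\Ex_r(f)$ the {\bf excess of $f$ at scale $r$}.
\end{definition}

\begin{proposition}
\label{prop-differentiation}
Let $f$ be a step map.
\begin{enumerate}
\item $\phi_f(v)\leq|v|\Var(f)$ for every $v\in\R^2$.
\item If $R\subset(0,\infty)$ is a set of scales such that $r/r'>6$ for
all $r>r'$ in $R$, then
$$
\sum_{r\in R}\Ex_r(f)\;\leq\;12\Var(f)\,.
$$
\end{enumerate}
\end{proposition}
\begin{proof}
(1). Travel from $x$ to $x+v$, first horizontally and then vertically,
and bound $\|f(x+v)-f(x)\|$ by the sum of the jumps of $f$ along the way.
The side shared by two given adjacent unit squares is crossed for a set
of $x$ of area at most $|v|$. Integration in $x$ gives the claim.

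(2). Since $T$ is convex, $x\pm v\in T$ implies $x\in T$. Integrating the
three terms of the excess separately, we find
$$
\Exc_f(v)\leq2\phi_f(v)-\phi_f(2v)\,.
$$
Fix $v\neq0$ and put $a_i=2^{-i}\phi_f(2^iv)$ for $i\in\Z$. Then
$0\leq a_i\leq|v|\Var(f)$ by (1), and
$0\leq2^{-i}\Exc_f(2^iv)\leq2(a_i-a_{i+1})$. Therefore
$$
\sum_{i\in\Z}2^{-i}\Exc_f(2^iv)\leq2|v|\Var(f)\,.
$$
Splitting the plane into dyadic annuli and rescaling each one gives
\begin{align*}
\int_{\R^2}\Exc_f(v)\,\frac{dv}{|v|^3}
&=\int_{1\leq|v|<2}\;\sum_{i\in\Z}2^{-i}\Exc_f(2^iv)\,\frac{dv}{|v|^3}\\
&\leq2\Var(f)\int_{1\leq|v|<2}\frac{dv}{|v|^2}
\;=\;(16\ln2)\Var(f)\,.
\end{align*}
The annuli $\{2r\leq|v|\leq12r\}$, $r\in R$, are disjoint, and (2)
follows.
\end{proof}

\section{The rigidity of almost monotone sets}
\label{sec-rigidity}

The {\bf frame} of size $r$ centered at $o\in\R^2$ is the set
$\{x: r<|x-o|<13r\}$, and its {\bf hole} is $\{x:|x-o|<r\}$. This section
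is devoted to the following estimate.

\begin{theorem}
\label{thm-rigidity}
Let $f,f':T\to L^1$ be step maps and let $r>0$. Suppose that
$O\subset T$ is a finite set such that the squares $\{x:|x-o|<13r\}$,
$o\in O$, are pairwise disjoint and contained in $T$, and that $f=f'$ on
the frames of size $r$ centered at the points of $O$. Let $U$ be the
union of the holes of these frames. Then for all $0<t\leq1$,
$$
\frac1r\int_U\|f(x)-f'(x)\|\,dx\;\lesssim\;
t\,\Var(f)+\frac1t\big(\Ex_r(f)+\Ex_r(f')\big)\,.
$$
\end{theorem}

We first work with one cut and one frame. Let $F$ be the frame of size
$1$ centered at the origin, let $B=(-1,1)^2$ be its hole, and let
$$
A=\{v:2\leq|v|\leq12\}\,.
$$
Note that $x\pm v\in F$ whenever $x\in B$ and $v\in A$. Fix a Borel
function $\chi:F\to\{0,1\}$, and put
$$
\osc(\chi)=\int_F\int_F|\chi(y)-\chi(y')|\,dy\,dy'\,.
$$
The {\bf defect} of a point $x\in B$ is
$$
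a(x)=\Leb\big(\{v\in A:\chi(x+v)=\chi(x-v)\}\big)\,,
$$
and we let $S_t=\{x\in B:a(x)\leq t\}$.

The model case is that in which $\chi$ is the characteristic function of
a half-plane bounded by a line through the origin. Then $a(x)$ is
comparable to the distance from $x$ to that line, and $S_t$ is
essentially a strip of width $t$. We will show that no function $\chi$
does better, in three steps:
\begin{enumerate}
\item Lemma \ref{lem-diameter}: if $S_t$ is nonempty, then $\chi$ looks
substantially different in two small windows inside $F$.
\item Lemma \ref{lem-packing}: as a window moves from one position to the
other, it yields about $1/t$ disjoint translates of $2S_t$.
\item Lemma \ref{lem-twocuts}: two extensions of $\chi$ to the hole can
disagree outside $S_t$ only at the price of excess.
\end{enumerate}

The windows are parametrized by the connected set
$$
W=\{w:4\leq|w|\leq10\}\,.
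$$
For $w\in W$, define $g_w\in L^1(B)$ by $g_w(y)=\chi(-w-y)$. The map
$w\mapsto g_w$ is continuous, by the continuity of translation in $L^1$.

\begin{lemma}
\label{lem-diameter}
Suppose $0<t\leq1$ and $S_t\neq\emptyset$. Then $\osc(\chi)\geq4$, and
there are $w,w'\in W$ with $\|g_w-g_{w'}\|\geq\frac14$.
\end{lemma}
\begin{proof}
Take $x\in S_t$ and $e=(7,0)$. Let $p_\pm$ be the mean of $\chi$ over the
square $x\pm e+B\subset F$. Since $e+B\subset A$, we have
$\chi(x+e+y)+\chi(x-e-y)=1$ for all $y\in B$ outside a set of area at
most $t$. As $\Leb(B)=4$, it follows that $|p_++p_--1|\leq\frac14$. Hence
$$
p_+(1-p_-)+p_-(1-p_+)
=\frac{1+(p_+-p_-)^2-(p_++p_--1)^2}2\;\geq\;\frac14\,.
$$
Multiplying by $\Leb(B)^2=16$, we obtain
$$
\int_B\int_B|\chi(x+e-y)-\chi(x-e-y')|\,dy\,dy'\;\geq\;4\,,
$$
and in particular $\osc(\chi)\geq4$.

Now substitute $y'=y-\xi$. The vector $\xi$ lies in $2B$, which has area
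$16$, so for some $\xi\in2B$,
$$
\int_B|\chi(x+e-y)-\chi(x-e+\xi-y)|\,dy\;\geq\;\frac14\,.
$$
The left side is $\|g_w-g_{w'}\|$ for $w=-x-e$ and $w'=-x+e-\xi$. Both
points lie in $W$.
\end{proof}

\begin{lemma}
\label{lem-packing}
If $0<t\leq1$, then $\Leb(S_t)\leq432\,t\osc(\chi)$.
\end{lemma}
\begin{proof}
We may assume that $S_t\neq\emptyset$. Let $x\in S_t$ and $w\in W$. For
$y\in B$, the vector $v=w+x+y$ lies in $A$, and
$$
x+v=w+2x+y\,,\qquad x-v=-w-y\,.
$$
Since $a(x)\leq t$, this gives
$$
\int_B\big|g_w(y)-\big(1-\chi(w+2x+y)\big)\big|\,dy\;\leq\;t\,.
$$
The function to which $g_w$ is compared here depends only on the point
$w+2x$. Consequently,
\begin{equation}
\label{eqn-disjoint}
(w+2S_t)\cap(w'+2S_t)\neq\emptyset
\quad\Longrightarrow\quad\|g_w-g_{w'}\|\leq2t\,.
\end{equation}

By Lemma \ref{lem-diameter}, there is a $w_0\in W$ such that the
continuous function $w\mapsto\|g_w-g_{w_0}\|$ takes a value at least
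$\frac14$. Since $W$ is connected, we can choose $w_i\in W$ with
$\|g_{w_i}-g_{w_0}\|=3ti$ for each integer $1\leq i\leq1/(12t)$. Counting
$w_0$, these are at least $1/(12t)$ points, and
$\|g_{w_i}-g_{w_j}\|\geq3t$ when $i\neq j$. By (\ref{eqn-disjoint}), the
sets $w_i+2S_t$ are pairwise disjoint. Each has area $4\Leb(S_t)$ and
lies in $(-12,12)^2$. Thus
$$
\frac{4\,\Leb(S_t)}{12t}\leq576\,,
$$
that is, $\Leb(S_t)\leq1728\,t$. Now use $\osc(\chi)\geq4$.
\end{proof}

\begin{lemma}
\label{lem-twocuts}
Let $\chi,\chi':F\cup B\to\{0,1\}$ be Borel functions which agree on $F$.
Then for $0<t\leq1$,
$$
\int_B|\chi-\chi'|\,dx\leq432\,t\osc(\chi)
+\frac1{2t}\int_B\int_A(\exc_\chi+\exc_{\chi'})(x,v)\,dv\,dx\,,
$$
where $\osc(\chi)$ is computed on $F$.
\end{lemma}
\begin{proof}
Define $a(x)$ and $S_t$ using the common restriction to $F$. Suppose that
$x\in B$ and $\chi(x)\neq\chi'(x)$. If $v\in A$ and
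$\chi(x+v)=\chi(x-v)$, then this common value differs from either
$\chi(x)$ or $\chi'(x)$. By (\ref{eqn-cutexcess}), one of the two
excesses at $(x,v)$ equals $2$. Therefore
$$
\int_A(\exc_\chi+\exc_{\chi'})(x,v)\,dv\;\geq\;2a(x)\,,
$$
and the right side exceeds $2t$ unless $x\in S_t$. So the second term in
the lemma bounds the area of $\{\chi\neq\chi'\}\setminus S_t$. The first
term bounds the area of $S_t$, by Lemma \ref{lem-packing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigidity}]
Apply (\ref{eqn-cuts}) to the finite set $Y=f(T)\cup f'(T)$. For each
$E\subset Y$, the functions $\chi_E\circ f$ and $\chi_E\circ f'$ agree on
the frame $F_o=o+rF$, for every $o\in O$. Rescale by $x\mapsto o+rx$,
apply Lemma \ref{lem-twocuts}, and sum over $E$ with the weights
$\sigma_E$. Writing $B_o=o+rB$, the result is
\begin{align*}
\frac1r\int_{B_o}\|f-f'\|\,dx\;\leq\;&
\frac{432\,t}{r^3}\int_{F_o}\int_{F_o}\|f(y)-f(y')\|\,dy\,dy'\\
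&+\frac1{2t\,r^3}\int_{B_o}\int_{rA}(\exc_f+\exc_{f'})(x,v)\,dv\,dx\,.
\end{align*}
Now sum over $o\in O$. The frames are disjoint and have diameter $26r$,
so by Proposition \ref{prop-differentiation}(1),
$$
\sum_{o\in O}\int_{F_o}\int_{F_o}\|f(y)-f(y')\|\,dy\,dy'
\leq\int_{|v|\leq26r}\phi_f(v)\,dv\lesssim r^3\Var(f)\,.
$$
The holes are also disjoint, and $r^{-3}\leq12^3|v|^{-3}$ on $rA$. Since
the excess is nonnegative, the remaining terms add up to
$\lesssim t^{-1}(\Ex_r(f)+\Ex_r(f'))$.
\end{proof}

\section{The graphs $X(m,N)$}
\label{sec-spaces}

Fix an even integer $m\geq4$ and an integer $N\geq1$. Let $H$, $\Om$,
$\tau_c$ and $b$ be as in Section \ref{sec-prelim}, and put
$$
L=14^6\,,\qquad M=6Lb\,.
$$

\subsection*{The gluing pattern}
A {\bf digit} is an element $q$ of $\{0,\dots,M-1\}^2$, which we picture
as the unit square $q+[0,1]^2$. Tile the middle square $[2Lb,4Lb]^2$ by
$b^2$ squares of side $2L$, called {\bf blocks}. Their centers have
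integer coordinates. We distinguish three disjoint kinds of digits:
\begin{itemize}
\item $q$ is a {\bf core} digit if its square lies in $\{|x-o|\leq1\}$
for some block center $o$. There are $4b^2$ core digits.
\item $q$ has {\bf color} $c\in\{1,\dots,5\}$ if its square lies in
$\{14^c\leq|x-o|\leq13\cdot14^c\}$ for some block center $o$.
\item $q$ is a {\bf rim} digit if one of its coordinates is $0$ or $M-1$.
\end{itemize}
The squares of two digits of different colors are at distance at least
$1$, as are the squares of a core digit and a colored digit. The squares
of a core digit and a rim digit are at distance at least $b$.

Each digit $q$ determines an equivalence relation $\sim_q$ on $\Om$. If
$q$ is a rim digit, all elements are equivalent. If $q$ has color $c$,
the classes are the orbits of $\tau_c$. For every other digit, including
the core digits, $\sim_q$ is equality.

\subsection*{Sheets and cells}
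Put $\ell_j=M^{N-j}$ for $0\leq j\leq N$. From now on $T=[0,\ell_0)^2$
and $\La=T\cap\Z^2$. Each $z\in\La$ has a unique expansion
$z=\sum_{j=1}^N\ell_jz_j$ with digits $z_j$. A {\bf $j$-square} is the
set of points of $\La$ with prescribed digits $z_1,\dots,z_j$; it is an
$\ell_j\times\ell_j$ subgrid. Its {\bf boundary} consists of its first
and last rows and columns.

\begin{definition}
Let $V$ be the quotient of $\La\times\Om^N$ in which $(z,\om)$ is
identified with $(z,\om')$ whenever $\om_j\sim_{z_j}\om'_j$ for every
$j$. Write $[z,\om]$ for the class of $(z,\om)$. The graph $X=X(m,N)$ has
vertex set $V$, and an edge joining $[z,\om]$ to $[z',\om]$ for each
$\om\in\Om^N$ and each edge $zz'$ of $\La$.
\end{definition}

Let $\pi:V\to\La$ be the projection. For fixed $\om$, the vertices
$[z,\om]$ form a copy of $\La$, which we call a {\bf sheet}. All sheets
share the vertex over the origin, so $X$ is connected. Clearly
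\begin{equation}
\label{eqn-size}
\#V\leq(M^2m)^N\,.
\end{equation}

A {\bf $j$-cell} is the set of vertices $[z,\om]$ obtained by prescribing
the digit $z_i$ and the $\sim_{z_i}$-class of $\om_i$ for each $i\leq j$.
The $j$-cells partition $V$, and the $N$-cells are single vertices. For
$j<N$, a $j$-cell is the union of at most $M^2m$ of the $(j+1)$-cells,
which we call its {\bf children}.

\begin{lemma}
\label{lem-cells}
Let $Q$ be a $j$-cell.
\begin{enumerate}
\item $Q$ has exactly one vertex over each boundary point of the
$j$-square $\pi(Q)$.
\item An edge of $X$ with exactly one end in $Q$ projects to an edge
which leaves $\pi(Q)$.
\item The diameter of $Q$ is at most $4(\ell_j-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
At a boundary point of a $j$-square, all digits after the $j$-th are rim
digits. This gives (1). If $z$ and $z'$ lie in one $j$-square, then
$[z,\om]$ and $[z',\om]$ lie in one $j$-cell, which gives (2). For (3),
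each vertex of $Q$ can be joined within a sheet, in at most $2(\ell_j-1)$
steps, to the unique vertex of $Q$ over the lower left corner of
$\pi(Q)$.
\end{proof}

The vertices in (1) form the {\bf ring} of $Q$.

\subsection*{Distances between sheets}

\begin{lemma}
\label{lem-distance}
If $z_j$ is a core digit, then for all $\om,\om'\in\Om^N$,
$$
d_X([z,\om],[z,\om'])\;\geq\;\ell_j\,\min\{d_H(\om_j,\om'_j),\,b\}\,.
$$
\end{lemma}
\begin{proof}
Consider a path of length $p$ between the two vertices, with projection
$z=z^0,z^1,\dots,z^p=z$. For $1\leq i\leq p$ choose a sheet $\om^i$
containing its $i$-th edge, and put $\om^0=\om$ and $\om^{p+1}=\om'$. Let
$q_i$ be the $j$-th digit of $z^i$, and let $u_i$ be the $j$-th
coordinate of $\om^i$. Since $[z^i,\om^i]=[z^i,\om^{i+1}]$, we have
$u_i\sim_{q_i}u_{i+1}$ for $0\leq i\leq p$.

The projected path cannot leave its $(j-1)$-square before some $q_i$ is a
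rim digit. If a rim digit occurs, the path has therefore traveled at
least $b\,\ell_j$, and we are done.

Otherwise, $u_{i+1}\in\{u_i,\tau_cu_i\}$ when $q_i$ has color $c$, and
$u_{i+1}=u_i$ when $q_i$ has no color. Discard the uncolored terms from
$q_0,\dots,q_p$, and divide the rest into maximal runs of a single color.
Let $s$ be the number of runs. As $\tau_c$ is an involution, the net
effect of one run is to move $u_i$ along at most one edge of $H$. Hence
$d_H(\om_j,\om'_j)\leq s$. The path takes at least $\ell_j$ steps to get
from $z$ to the first run, and at least $\ell_j$ steps between
consecutive runs. So $p\geq s\,\ell_j$.
\end{proof}

\subsection*{The doubling constant}

\begin{lemma}
\label{lem-doubling}
The doubling constant of $X$ is at most $9M^4m^4$.
\end{lemma}
\begin{proof}
Consider the ball of radius $r$ about a vertex $x$; we may assume that
$r\geq1$. Let $j\geq0$ be the least index with $\ell_{j+1}\leq r$.

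We claim that the ball meets at most $9m^2$ of the $j$-cells. This is
clear if $j=0$. If $j\geq1$, then $r<\ell_j$. Let $R$ be the rectangle
formed by the $j$-square containing $\pi(x)$ and its neighbors, including
the diagonal ones. It consists of between four and nine $j$-squares, and
each point of the ball is joined to $x$ by a path lying over $R$.

Let $i_0\leq j$ be the least index such that $R$ is not contained in an
$i_0$-square. By Lemma \ref{lem-cells}(2), the ball lies in a single
$(i_0-1)$-cell. Moreover, $R$ straddles a line separating two adjacent
$i_0$-squares, so each point of $R$ lies in one of the $2\ell_j$ rows, or
columns, nearest to this line on one side or the other. For $i_0<i<j$ we
have $\ell_i\geq2\ell_j$. Thus for these $i$ the $i$-th digit of every
point of $R$ is a rim digit, and there is only one class for $\om_i$. A
$j$-cell meeting the ball is therefore determined by its $j$-square and
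by the classes of $\om_{i_0}$ and $\om_j$. This proves the claim.

Each $j$-cell is the union of at most $(M^2m)^2$ cells of index
$\min\{j+2,N\}$. By Lemma \ref{lem-cells}(3), these are single points or
have diameter at most $4\ell_{j+2}\leq4r/M\leq r/2$.
\end{proof}

\section{The proof of Theorem \ref{thm-main}}
\label{sec-proofmain}

The estimates for single sheets combine to give a Poincar\'e-type
inequality on $X(m,N)$. Let $C_j$ be the set of $z\in\La$ such that $z_j$
is a core digit, so that
\begin{equation}
\label{eqn-cores}
\#C_j=\frac{4b^2}{M^2}\,M^{2N}=\frac{M^{2N}}{9L^2}\,.
\end{equation}
For $\om\in\Om^N$ and $u\in\Om$, let $\om^{j,u}$ be the result of
replacing the $j$-th coordinate of $\om$ by $u$.

\begin{proposition}
\label{prop-poincare}
Every map $f:V\to L^1$ satisfies
$$
\sum_{j=1}^N\frac1{\ell_j}\sum_{z\in C_j}
\E_{\om,u}\big\|f[z,\om]-f[z,\om^{j,u}]\big\|
\;\lesssim\;\sqrt N\;\E_\om\sum_{zz'}\big\|f[z,\om]-f[z',\om]\big\|\,,
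$$
where the last sum is over the edges of $\La$.
\end{proposition}
\begin{proof}
Let $f_\om:T\to L^1$ be the step map with $f_\om(z)=f[z,\om]$ for
$z\in\La$. The right side of the inequality is
$\sqrt N\,\E_\om\Var(f_\om)$.

Fix an index $j$ and a color $c$, and put $r=r_{j,c}=14^c\ell_j$. Let
$\tau_{j,c}$ be the permutation of $\Om^N$ which applies $\tau_c$ to the
$j$-th coordinate. Then $[z,\om]=[z,\tau_{j,c}\om]$ whenever $z_j$ has
color $c$.

Each $(j-1)$-square carries a copy of the gluing pattern, enlarged by the
factor $\ell_j$. Let $O$ be the set of block centers in all these copies.
The squares $\{|x-o|<13r\}$, $o\in O$, lie in distinct enlarged blocks,
so they are disjoint and contained in $T$. The maps $f_\om$ and
$f_{\tau_{j,c}\om}$ agree on the frames of size $r$ centered at these
points, and the holes contain $z+[0,1)^2$ for every $z\in C_j$. Apply
Theorem \ref{thm-rigidity} to this pair of maps and average over $\om$.
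Since $r\lesssim\ell_j$, we get for $0<t\leq1$,
$$
\frac1{\ell_j}\sum_{z\in C_j}
\E_\om\big\|f[z,\om]-f[z,\tau_{j,c}\om]\big\|
\;\lesssim\;\E_\om\Big(t\Var(f_\om)+\frac1t\,\Ex_{r_{j,c}}(f_\om)\Big)\,.
$$

Any two of the $5N$ scales $r_{j,c}$ differ by a factor of at least $14$.
Summing over $j$ and $c$, and using Proposition
\ref{prop-differentiation}(2) on each sheet, we obtain
$$
\sum_{j=1}^N\frac1{\ell_j}\sum_{z\in C_j}\sum_{c=1}^5
\E_\om\big\|f[z,\om]-f[z,\tau_{j,c}\om]\big\|
\;\lesssim\;\Big(tN+\frac1t\Big)\,\E_\om\Var(f_\om)\,.
$$
Take $t=N^{-1/2}$. To finish, apply Lemma \ref{lem-expander}(1) to the
map $u\mapsto f[z,\om^{j,u}]$, for each $j$, $z$ and $\om$.
\end{proof}

We state the resulting distortion bound in a form which also applies to
the subgraph in the next section.

\begin{corollary}
\label{cor-distortion}
Let $d$ be a metric on $V$ such that $d\geq d_X$ and
\begin{equation}
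\label{eqn-average}
\sum_{zz'}d([z,\om],[z',\om])\leq6M^{2N}
\qquad\text{for every }\om\in\Om^N\,.
\end{equation}
Then $c_1(V,d)\gtrsim\sqrt N\,\log m$. In particular,
$c_1(X)\gtrsim\sqrt N\,\log m$.
\end{corollary}
\begin{proof}
Suppose $d(x,y)\leq\|f(x)-f(y)\|\leq D\,d(x,y)$ for all $x,y\in V$. By
Lemma \ref{lem-distance}, Lemma \ref{lem-expander}(2) and
(\ref{eqn-cores}), the left side in Proposition \ref{prop-poincare} is
$\gtrsim NM^{2N}\log m$. By (\ref{eqn-average}), the right side is at
most $6D\sqrt N\,M^{2N}$. Hence $D\gtrsim\sqrt N\,\log m$. The metric
$d_X$ satisfies (\ref{eqn-average}) because $\La$ has fewer than
$2M^{2N}$ edges.
\end{proof}

It remains to choose $m$ and $N$. Since $M\leq6Lm$, there is an absolute
constant $C_0$ such that $9M^4m^4\leq m^{C_0}$ for all even $m\geq4$. We
set $\la_0=4^{C_0}$.

\begin{lemma}
\label{lem-parameters}
If $\la_0\leq\la\leq n$, then there are an even $m\geq4$ and an
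$N\geq1$ such that
$$
9M^4m^4\leq\la\,,\qquad\la^N\leq n\,,\qquad
\sqrt N\,\log m\gtrsim\sqrt{\log\la\,\log n}\,.
$$
\end{lemma}
\begin{proof}
Let $m$ be the largest even integer with $m^{C_0}\leq\la$. Then $m\geq4$
and $\la<(m+2)^{C_0}\leq m^{2C_0}$, so $\log m\gtrsim\log\la$. Let
$N=\lfloor\log n/\log\la\rfloor$. Then $N\geq1$, and hence
$N\geq\log n/(2\log\la)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $X=X(m,N)$, with $m$ and $N$ given by Lemma \ref{lem-parameters}. It
has at most $\la^N\leq n$ points by (\ref{eqn-size}), and doubling
constant at most $\la$ by Lemma \ref{lem-doubling}. Corollary
\ref{cor-distortion} gives the lower bound on $c_1(X)$. The matching
upper bound is (\ref{eqn-descent}).
\end{proof}

\section{Subgraphs of small width}
\label{sec-width}

We now thin out $X(m,N)$ so as to make its separators small, while
retaining the hypotheses of Corollary \ref{cor-distortion}.

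\subsection*{Open edges}
The {\bf level} of an edge of $\La$ is the least $j$ such that its ends
lie in different $j$-squares. Horizontal edges which join the same two
columns have the same level, and similarly for vertical edges.

Consider a horizontal edge of level $j$ in row $y$, and let
$\bar y\in\{0,\dots,\ell_j-1\}$ be the residue of $y$ modulo $\ell_j$.
Call the edge {\bf open} if $\bar y=\ell_j-1$ or $\bar y$ is a multiple
of $\lceil\ell_j/N\rceil$. Define open vertical edges in the same way,
with rows replaced by columns. Let $G=G(m,N)$ be the graph with vertex
set $V$ which consists of the edges of $X$ lying over open edges.

\begin{lemma}
\label{lem-detour}
The graph $G$ is connected, and $c_1(G)\gtrsim\sqrt N\,\log m$.
\end{lemma}
\begin{proof}
First, the edges which run along the boundary of a $j$-square are open.
Indeed, a horizontal edge in its first or last row has some level $i>j$,
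and the number of that row is congruent to $0$ or $\ell_i-1$ modulo
$\ell_i$. Vertical edges are treated alike.

Now take an edge of level $j$, say a horizontal one. It joins the facing
sides of two $j$-squares. Walk down one side until $\bar y$ is a multiple
of $\lceil\ell_j/N\rceil$, cross over, and walk back up the other side.
This joins the ends of the edge by a path of open edges, of length at
most $1+2\ell_j/N$, and the path lifts to every sheet. Thus each sheet is
connected in $G$, and so is $G$ itself.

There are at most $2M^{2N}/\ell_j$ edges of level $j$ in $\La$. For every
$\om$ we therefore have
$$
\sum_{zz'}d_G([z,\om],[z',\om])\;\leq\;2M^{2N}
+\sum_{j=1}^N\frac{2M^{2N}}{\ell_j}\cdot\frac{2\ell_j}N\;=\;6M^{2N}\,.
$$
Since $d_G\geq d_X$, Corollary \ref{cor-distortion} applies.
\end{proof}

\begin{lemma}
\label{lem-width}
The graph $G$ has treewidth at most $8NM^2m$ and pathwidth at most
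$8N^2M^2m$.
\end{lemma}
\begin{proof}
The edges which leave a $j$-square through a given side have a common
level $i\leq j$, and their residues $\bar y$ modulo $\ell_i$ are $\ell_j$
consecutive integers. At most $N$ of these are multiples of
$\lceil\ell_i/N\rceil$, because $\ell_j\leq\ell_i$. So at most
$4(N+1)\leq8N$ open edges leave the square. For a cell $Q$, let $P_Q$ be
the set of vertices of $Q$ which have a $G$-neighbor outside $Q$. By
parts (1) and (2) of Lemma \ref{lem-cells}, $\#P_Q\leq8N$.

The $j$-cells with $j<N$ form a tree under inclusion. Give each such cell
$Q$ the bag
$$
\beta(Q)=\bigcup_{Q'\text{ a child of }Q}P_{Q'}\,,
$$
which has at most $8NM^2m$ elements. Both ends of an edge of $G$ lie in
the bag of the smallest cell containing them. Next, let $x$ be a vertex,
and let $Q_0\supset\dots\supset Q_N=\{x\}$ be the cells containing it.
These are the only cells whose bags can contain $x$, and
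$x\in\beta(Q_j)$ if and only if $x\in P_{Q_{j+1}}$. Now $x\in P_{Q_N}$,
and $x\in P_{Q_j}$ implies $x\in P_{Q_{j+1}}$. Hence the indices $j$ with
$x\in\beta(Q_j)$ form an interval ending at $N-1$, and we have a tree
decomposition.

To get a path decomposition, list the $(N-1)$-cells in depth-first order,
and give each of them the union of the $N$ bags $\beta(Q)$ with $Q$
containing it. A vertex $x$ then appears exactly at the $(N-1)$-cells
inside the largest $Q$ with $x\in\beta(Q)$, and these are consecutive in
the list.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-treewidth}]
Apply Lemma \ref{lem-parameters} with $\la=k/\log n$, and take
$G=G(m,N)$. By (\ref{eqn-size}), it has at most $\la^N\leq n$ vertices.
Since $N\leq\log n$, its treewidth is at most $8NM^2m\leq\la N\leq k$.
Lemma \ref{lem-detour} gives the asserted lower bound.

If $k\geq(\log n)^{1+\delta}$, then $k/\log n\geq k^{\delta/(1+\delta)}$,
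and this exceeds $\la_0$ for large $n$. So the lower bound has order
$\sqrt{\log k\,\log n}$. Attaching leaves brings the number of vertices
up to $n$ without raising the treewidth or lowering the distortion. For
$K_k$-minor-free graphs, replace $k$ by $k-2$ in the first part of the
theorem. The matching upper bounds are those of \cite{klmn,ffi,cf} quoted
in the introduction.
\end{proof}

\subsection*{Shortest path decompositions}
For the last theorem we return to the full graph $X$.

\begin{lemma}
\label{lem-spd}
The graph $X(m,N)$ has a shortest path decomposition of depth at most
$4M^2mN$.
\end{lemma}
\begin{proof}
Call a path in $X$ a {\bf segment} if it projects bijectively onto an
interval in a row or column of $\La$; single vertices are allowed. As
$\pi$ does not increase distances, a segment is a shortest path in every
subgraph containing it. Suppose that an induced subgraph contains $s$
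disjoint segments, and that the components left after deleting them have
depth at most $t$. Then each of its own components has depth at most
$s+t$. This follows by induction on $s$, deleting one segment at a time.

For a $j$-cell $Q$ with $j\geq1$, let $Q^\circ$ be the complement in $Q$
of its ring. For the $0$-cell put $Q^\circ=V$. We show by downward
induction on $j$ that the components of the subgraph induced on
$Q^\circ$ have depth at most $4M^2m(N-j)$.

If $j=N$, then $Q^\circ$ is empty. If $j<N$, the ring of each child $Q'$
is a disjoint union of at most four segments. Each of these meets
$Q^\circ$ in a segment or not at all, since $Q^\circ$ is the part of $Q$
lying over a square subgrid. Deleting these at most $4M^2m$ disjoint
segments from $Q^\circ$ leaves the union of the sets $(Q')^\circ$. By
Lemma \ref{lem-cells}(2), no edge joins two of these sets, and the
inductive hypothesis applies to each of them.
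\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pathwidth}]
Take $m=4$, so that $M$ is an absolute constant. We may assume that
$k\geq32M^2$, since otherwise a single edge will do.

For (1), let $N=\lfloor k/(16M^2)\rfloor$ and $X=X(4,N)$. By Lemma
\ref{lem-spd} the depth is at most $k$, and by Corollary
\ref{cor-distortion}, $c_1(X)\gtrsim\sqrt N\gtrsim\sqrt k$. Sharpness is
the upper bound of \cite{afgn}.

For (2), let $N=\lfloor\sqrt{k/(32M^2)}\rfloor$ and $G=G(4,N)$. By Lemma
\ref{lem-width} the pathwidth is at most $k$, and by Lemma
\ref{lem-detour}, $c_1(G)\gtrsim\sqrt N\gtrsim k^{1/4}$.
\end{proof}

\begin{thebibliography}{KLMN05}

\bibitem[AFGN22]{afgn}
I.~Abraham, A.~Filtser, A.~Gupta, and O.~Neiman.
\newblock Metric embedding via shortest path decompositions.
\newblock {\em SIAM J. Comput.}, 51(2):290--314, 2022.
\newblock arXiv:1708.04073.

\bibitem[AR98]{ar}
Y.~Aumann and Y.~Rabani.
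\newblock An $O(\log k)$ approximate min-cut max-flow theorem and
approximation algorithm.
\newblock {\em SIAM J. Comput.}, 27(1):291--301, 1998.

\bibitem[Aro98]{arora}
S.~Arora.
\newblock Polynomial time approximation schemes for Euclidean traveling
salesman and other geometric problems.
\newblock {\em J. ACM}, 45(5):753--782, 1998.

\bibitem[Bol88]{bollobas}
B.~Bollob\'as.
\newblock The isoperimetric number of random regular graphs.
\newblock {\em European J. Combin.}, 9(3):241--244, 1988.

\bibitem[CF25]{cf}
J.~Conroy and A.~Filtser.
\newblock How to protect yourself from threatening skeletons: optimal
padded decompositions for minor-free graphs.
\newblock arXiv:2504.00278, 2025.

\bibitem[CK10a]{ckbv}
J.~Cheeger and B.~Kleiner.
\newblock Differentiating maps into $L^1$, and the geometry of BV
functions.
\newblock {\em Ann. of Math. (2)}, 171(2):1347--1385, 2010.

\bibitem[CK10b]{ckmon}
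J.~Cheeger and B.~Kleiner.
\newblock Metric differentiation, monotonicity and maps to $L^1$.
\newblock {\em Invent. Math.}, 182(2):335--370, 2010.

\bibitem[CKN11]{ckn}
J.~Cheeger, B.~Kleiner, and A.~Naor.
\newblock Compression bounds for Lipschitz maps from the Heisenberg group
to $L_1$.
\newblock {\em Acta Math.}, 207(2):291--373, 2011.

\bibitem[DL97]{dl}
M.~Deza and M.~Laurent.
\newblock {\em Geometry of cuts and metrics}.
\newblock Springer, Berlin, 1997.

\bibitem[FFI{$^+$}25]{ffi}
A.~Filtser, T.~Friedrich, D.~Issac, N.~Kumar, H.~Le, N.~Mallek, and
Z.~Zeif.
\newblock Optimal padded decomposition for bounded treewidth graphs.
\newblock {\em TheoretiCS}, Article 22, 2025.
\newblock arXiv:2407.12230.

\bibitem[GKL03]{gkl}
A.~Gupta, R.~Krauthgamer, and J.~R. Lee.
\newblock Bounded geometries, fractals, and low-distortion embeddings.
\newblock In {\em 44th Symposium on Foundations of Computer Science},
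pages 534--543, 2003.

\bibitem[GNRS04]{gnrs}
A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair.
\newblock Cuts, trees and $\ell_1$-embeddings of graphs.
\newblock {\em Combinatorica}, 24(2):233--269, 2004.

\bibitem[JLM11]{jlm}
A.~Jaffe, J.~R. Lee, and M.~Moharrami.
\newblock On the optimality of gluing over scales.
\newblock {\em Discrete Comput. Geom.}, 46(2):270--282, 2011.
\newblock arXiv:0910.0277.

\bibitem[KLMN05]{klmn}
R.~Krauthgamer, J.~R. Lee, M.~Mendel, and A.~Naor.
\newblock Measured descent: a new embedding method for finite metrics.
\newblock {\em Geom. Funct. Anal.}, 15(4):839--858, 2005.

\bibitem[Laa00]{laakso}
T.~J. Laakso.
\newblock Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak
Poincar\'e inequality.
\newblock {\em Geom. Funct. Anal.}, 10(1):111--123, 2000.

\bibitem[LLR95]{llr}
N.~Linial, E.~London, and Y.~Rabinovich.
\newblock The geometry of graphs and some of its algorithmic
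applications.
\newblock {\em Combinatorica}, 15(2):215--245, 1995.

\bibitem[LR10]{lr}
J.~R. Lee and P.~Raghavendra.
\newblock Coarse differentiation and multi-flows in planar graphs.
\newblock {\em Discrete Comput. Geom.}, 43(2):346--362, 2010.

\bibitem[LS11]{ls}
J.~R. Lee and A.~Sidiropoulos.
\newblock Near-optimal distortion bounds for embedding doubling spaces
into $L_1$.
\newblock In {\em 43rd Symposium on Theory of Computing}, pages 765--772,
2011.

\bibitem[NY17]{ny17}
A.~Naor and R.~Young.
\newblock The integrality gap of the Goemans--Linial SDP relaxation for
Sparsest Cut is at least a constant multiple of $\sqrt{\log n}$.
\newblock In {\em 49th Symposium on Theory of Computing}, 2017.
\newblock arXiv:1704.01200.

\bibitem[NY18]{ny18}
A.~Naor and R.~Young.
\newblock Vertical perimeter versus horizontal perimeter.
\newblock {\em Ann. of Math. (2)}, 188(1):171--279, 2018.

\bibitem[Ope26]{openai}
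OpenAI.
\newblock $L_1$ embeddings of graphs of bounded treewidth.
\newblock Preprint, github.com/openai/math, September 2026.

\bibitem[Tal04]{talwar}
K.~Talwar.
\newblock Bypassing the embedding: algorithms for low dimensional
metrics.
\newblock In {\em 36th Symposium on Theory of Computing}, pages 281--290,
2004.

\end{thebibliography}

\end{document}
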